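\documentclass[leqno,10pt]{article}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
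\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\def\sn{\smallskip\noindent}

\title{Zero-cycles and Somekawa $K$-groups over $p$-adic fields\\
of large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Albanese kernel of a smooth projective variety of dimension $d$
over a $p$-adic field is the direct sum of a finite group and a divisible group
whenever $p>(d+4)\,(d+1)!$.
This proves a conjecture of Colliot-Th\'el\`ene, in each dimension, for all but
finitely many primes. Nothing is assumed about the reduction of the variety,
the existence of a regular model, or the ramification of the base field.
We deduce the corresponding statement for Somekawa $K$-groups of abelian varieties.
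The proof covers the points of the variety, up to extensions of degree prime to $p$,
by finitely many regular schemes lifted from characteristic $p$.
\end{abstract}

\section{Introduction}

J.-L.~Colliot-Th\'el\`ene asked in \cite{CT95} how much of the structure of the
Jacobian of a $p$-adic curve survives for zero-cycles in higher dimension.
Let $k$ be a finite extension of $\Q_p$ and $X$ a smooth projective geometrically
connected variety over $k$. Write $A_0(X)\subset \CH_0(X)$ for the classes of
degree $0$, and
\[
  T(X):=\Ker\bigl(A_0(X)\to \Alb_X(k)\bigr)
\]
for the Albanese kernel. The expected answer is the following
(\cite{RS00}, Conj.~3.5.4; \cite{SS10}, Conj.~0.1).

\begin{conjecture*}
The group $T(X)$ is the direct sum of a finite group and a divisible group.
\end{conjecture*}

\noindent
For a product of curves with rational points, $T(X)$ is a sum of the groups
$K(k;A_1,\dots,A_r)$ of Kato and Somekawa \cite{Som90}, with $r\ge2$ and the $A_i$
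Jacobians. The additive variant of these groups is described by K\"ahler
differentials in T.~Hiranouchi's paper \cite{Hir14}, which was our starting point.
For abelian varieties no such description is available, and already the finiteness
of $K(k;A_1,A_2)/p$ is a serious question.

The part of the conjecture prime to $p$ is known. By the work of S.~Saito and K.~Sato
\cite{SS10}, combined with Gabber's refinement of de Jong's alterations,
\begin{equation}\label{eq:SS}
  A_0(X)/\ell\ \text{ is finite for all primes $\ell\ne p$, and is zero for almost all $\ell$}
\end{equation}
(\cite{CT11}, Thm.~0.2). At the prime $p$, W.~Raskind and M.~Spiess \cite{RS00} treated
products of curves whose Jacobians have a mixture of good ordinary and split
multiplicative reduction. E.~Gazaki and I.~Leal \cite{GL22} treated products of elliptic
curves with good or split multiplicative reduction, at most one being supersingular.
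An approach for varieties with good reduction was proposed in \cite{KEW16} and
studied in \cite{Lud18}. The cycle map modulo $p$ need not be injective, even for
the square of an elliptic curve \cite{Hir26}, so \'etale cohomology does not
directly bound $\CH_0(X)/p$.

For a general $X$ there is a further obstacle. No regular model of $X$ is known
to exist. An alteration provides one, but its degree may be divisible by $p$, and
then the usual norm argument says nothing about $\CH_0(X)/p$.
The aim of this paper is to remove this obstacle when $p$ is large in terms of the
dimension alone.

\begin{theorem}[Thm.~\ref{thm:main}]
Let $X$ be a smooth projective geometrically connected variety of dimension $d$
over a finite extension $k$ of $\Q_p$. If $p>(d+4)\,(d+1)!$, then $T(X)$ is the
direct sum of a finite group and a divisible group. Moreover
\[
  A_0(X)\simeq \Z_p^{\,[k:\Q_p]\dim\Alb_X}\oplus(\text{finite})\oplus(\text{divisible}).
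\]
\end{theorem}

\noindent
For instance, the conjecture holds for every threefold over every $p$-adic field
with $p\ge173$. For Somekawa $K$-groups and rationally connected varieties we
obtain the following.

\begin{theorem}[Cor.~\ref{cor:Som}]
Assume $p>(d+4)\,(d+1)!$.

\sn
$\mathrm{(i)}$ Let $A_1,\dots,A_r$ $(r\ge2)$ be abelian varieties over $k$ with arbitrary
reduction. Suppose that $\sum\dim A_i\le d$, or that $r\le d$ and the $A_i$ are
Jacobians of curves with rational points. Then $K(k;A_1,\dots,A_r)$ is the
direct sum of a finite group and a divisible group.

\sn
$\mathrm{(ii)}$ The group $A_0(X)$ is finite for every smooth projective rationally
connected variety $X$ of dimension $d$ over $k$.
\end{theorem}

Our substitute for a regular model is Theorem~\ref{thm:cover}. It provides finitely
many regular $\Z_p$-schemes mapping to $X$ on their generic fibres, such that every
point of $X$, over any finite extension of $k$, is close to the image of an
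\emph{integral} point of one of them after a further extension of bounded degree
prime to $p$. The bound on $p$ comes from a single step, Lemma~\ref{lem:proj}.
We do not prove the conjecture for smaller primes.

\sn
\textit{Outline of this paper.}\
In Section~\ref{sec:chart} we uniformize valuations in characteristic $p$ after
extensions of degree prime to $p$, by averaging over a sequence of projections.
The argument uses a generic finite map to an affine space over the residue field,
and has no direct analogue over $\Z_p$.
Section~\ref{sec:Kahler} shows that a valuation ring of mixed characteristic
can be presented by equations all but one of which have an almost invertible
Jacobian matrix. In Section~\ref{sec:cover} these equations are solved in
characteristic $p$, the solution is uniformized there, and the result is lifted back.
This gives the regular schemes above.
In Section~\ref{sec:modp} we use them to write a closed point of degree $n$,
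modulo $p$, as a combination of points of degree $O(\log n)$, so that $\CH_0(X)/p$ is finite.
Section~\ref{sec:Alb} computes the rank of the completion of $A_0(X)$ and
finishes the proof.

Throughout, $p$ is an odd prime, and $L$ denotes a finite extension of $\Q_p$
with ring of integers $O_L$. We call a field \textit{pro-$p$} if its absolute Galois
group is a pro-$p$ group. Over such a field an irreducible polynomial has $p$-power
degree. Hence polynomials of degree $<p$ split, and every element has an
$e$-th root for $e$ prime to $p$.

Several ideas are borrowed. The factorial in Section~\ref{sec:chart} has the same
origin as in Mumford's bound for multiplicities on Chow semistable varieties
(\cite{Mum77}, Sect.~3; see also \cite{MS25}), and the induction there is Jung's method.
The polynomials of Section~\ref{sec:Kahler} are a form of MacLane's key polynomials,
which are applied to differentials and cotangent complexes of valuation rings in
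\cite{NS23} and \cite{Mae26}. The comparison of local fields modulo $p$ goes back to
Krasner and Deligne \cite{Del84}, and the use of ultraproducts to Ax and Kochen.
Lowering the degree of a point by means of a polynomial curve through it is
Deligne's device from the theory of $\ell$-adic sheaves \cite{EK12}.

\section{Charts in positive characteristic}\label{sec:chart}

In this section $\kappa$ is an infinite perfect field of characteristic $p$, and
$\OO$ is a henselian valuation ring containing $\kappa$, with residue field $\kappa$ and
valuation $\nu$. We assume that its fraction field $\Lambda$ is pro-$p$.

\begin{definition}
Let $s_1,\dots,s_n$ be elements of the maximal ideal of $\OO$, algebraically
independent over $\kappa$. The henselization $\kappa\{s\}$ of $\kappa[s_1,\dots,s_n]$ at the
origin is a subring of $\OO$, which we call a \textit{chart} of dimension $n$.
An element of $\Lambda^\times$ is \textit{monomial} in this chart if it is a unit of
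$\kappa\{s\}$ times $s_1^{a_1}\cdots s_n^{a_n}$ with $a_i\in\Z$.
\end{definition}

A monomial ideal becomes principal after successively blowing up intersections
of two components of the total transform of $\{s_1\cdots s_n=0\}$ \cite{Gow05}, and
the centre of $\nu$ on the result is a rational point. Therefore:

\sn
(M) \textit{Finitely many monomial elements remain monomial in a larger chart of the same
dimension, which contains those among them that lie in $\OO$.}

\begin{lemma}\label{lem:proj}
Let $K\subset\Lambda$ be finitely generated over $\kappa$, of transcendence degree $n\ge2$,
and let $f_1,\dots,f_r\in K^\times$. Assume $p>(n+3)\,n!$.
Then there are a chart $\kappa\{t\}$ of dimension $n$, a ring $\kappa\{t\}\subset R\subset\OO$
finite of degree $<p$ over $\kappa\{t\}$, and an element $\Delta\in\kappa\{t\}$ of order $<p$,
such that $R[1/\Delta]$ is \'etale over $\kappa\{t\}[1/\Delta]$ and $f_i\in R[1/\Delta]^\times$ for all $i$.
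\end{lemma}

\begin{proof}
\textit{The projections}:
Fix a normal projective model $Y$ of $K$ and a very ample divisor $H$, and put $h=H^n$.
Let $m$ be large; the implied constants below do not depend on $m$.
Put $W_0=H^0(Y,mH)\subset K$, and let $W_{j+1}\subset W_j$ consist of the elements whose
valuation is not minimal in $W_j$. It is a hyperplane, since the residue field is $\kappa$.
Choose a normal projective model $Y'\to Y$ on which every $W_j\neq0$ defines a morphism
$\varphi_j$ to a projective space. Let $L_j=\varphi_j^*\OO(1)$, and let $q_j$ be the image under
$\varphi_j$ of the centre of $\nu$. Then $\varphi_{j+1}$ is $\varphi_j$ followed by the projection from $q_j$,
and $L_j-L_{j+1}$ is the effective Cartier divisor $E_j=\varphi_j^{-1}(q_j)$.

Let $J$ be the first index for which $\varphi_J$ is not generically finite.
If its image has dimension $e<n$, then this image has degree at most
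$L_J^e\cdot H^{n-e}\le hm^e$. It is nondegenerate, so $\dim W_J=O(m^{n-1})$ and
\begin{equation}\label{eq:J}
  J=hm^n/n!+O(m^{n-1}).
\end{equation}
For a cycle $Z$ of dimension $e\ge1$ on $Y'$, put $\deg_jZ=L_j^e\cdot Z$, and let
$\mult_jZ$ be the multiplicity of $(\varphi_j)_*Z$ at $q_j$.
If no component of $Z$ is mapped to $q_j$, then (\cite{Ful98}, Sect.~4.3)
\begin{equation}\label{eq:drop}
  \deg_jZ-\deg_{j+1}Z=\mult_jZ .
\end{equation}
In particular the numbers $\mu_j:=\mult_jY'$ satisfy
\begin{equation}\label{eq:sum1}
  \sum_{j<J}\mu_j\le hm^n .
\end{equation}

\sn
\textit{The exceptional divisors}:
For $j<J$, let $\cZ_j$ be the finite set of prime divisors $F$ on $Y'$ with $\deg_iF=0$
for some $i\le j$. Thus $\cZ_0$ consists of the divisors exceptional over $Y$.
Let $D_j$ be the reduced divisor formed by $\cZ_j$ and by the strict transforms of the
components of the $\dv_Y(f_i)$. Then $\deg_0D_0=O(m^{n-1})$.
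As $L_j$ is trivial on $E_j$, we have
$\deg_{j+1}E_j=L_j^n-L_{j+1}^n=\mu_j$. Applying (\ref{eq:drop}) to the components
of $D_j$ not contained in $E_j$, we get
\[
  \deg_{j+1}D_j\le\deg_jD_j-\mult_jD_j+\mu_j .
\]
Since $\deg_{j+1}D_{j+1}=\deg_{j+1}D_j$ for $j+1<J$, summing gives
\begin{equation}\label{eq:sum2}
  \sum_{j<J}\mult_jD_j\le hm^n+O(m^{n-1}).
\end{equation}

\sn
\textit{The ramification divisors}:
The indices $j<J$ for which $\varphi_j$ is separable form an interval $0\le j<J'$.
For such $j$, choose general elements $u_0\in W_j$ and $u_1,\dots,u_n\in W_{j+1}$, and put
\[
  t_i=u_i/u_0,\qquad \omega_j=u_0^{n+1}\,dt_1\wedge\dots\wedge dt_n .
\]
The form $\omega_j$ is alternating and multilinear in $u_0,\dots,u_n$, and
$\bigwedge^{n+1}W_j$ is spanned by products of this type. As $\kappa$ is infinite,
we may assume that $\omega_j$ has the least possible order along every $F\in\cZ_j$
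among all forms made from $n+1$ elements of $W_j$.
We may also assume that $(t_1,\dots,t_n)$ is a reduction of the maximal ideal of
$\varphi_j(Y')$ at $q_j$.

Let $P_j$ be the part of $\dv(\omega_j)+(n+1)L_0$ whose components are not in $\cZ_j$.
It is effective, because $\dv_Y(\omega_j)+(n+1)mH\ge0$. The class of $\dv(\omega_j)$ is
independent of $j$, so the minimality of the orders gives
$\deg_{j+1}P_j\ge\deg_{j+1}P_{j+1}$ for $j+1<J'$. By (\ref{eq:drop}),
\begin{equation}\label{eq:sum3}
  \sum_{j<J'}\mult_jP_j\le\deg_0P_0=(n+1)hm^n+O(m^{n-1}).
\end{equation}

\sn
\textit{Averaging}:
Put $P_j=0$ for $J'\le j<J$. By (\ref{eq:J}), (\ref{eq:sum1}), (\ref{eq:sum2}) and
(\ref{eq:sum3}), the integers $\mu_j+\mult_j(D_j+P_j)$ for $j<J$ have mean at most
$(n+3)\,n!+O(1/m)$. For large $m$ one of them is therefore $<p$. Fix such a $j$.
Since $\deg\varphi_j\le\mu_j<p$, we have $j<J'$.

Let $Y_j$ be the normalization of $\varphi_j(Y')$ in $K$, and $R\subset\OO$ its henselian local
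ring at the centre of $\nu$. As $(t)$ is a reduction, $R$ is finite over $\kappa\{t\}$ of degree
at most $\mu_j$. For the same reason, the direct image in $\Spec\kappa\{t\}$ of the divisor
induced by $D_j+P_j$ on $\Spec R$ has multiplicity at most $\mult_j(D_j+P_j)$.
Let $\Delta$ be its equation. Along a prime divisor of $\Spec R$ which does not come from
$D_j+P_j$, the $f_i$ are units and $dt_1\wedge\dots\wedge dt_n$ does not vanish.
The lemma follows from the normality of $R$ and the purity of the branch locus.
\end{proof}

\begin{theorem}\label{thm:chart}
Let $K\subset\Lambda$ be finitely generated over $\kappa$, of transcendence degree $n$, and assume
$p>(n+3)\,n!$. Then every finite subset of $K^\times$ is monomial in some chart of dimension $n$.
\end{theorem}

\begin{proof}
This is clear for $n\le1$. Let $n\ge2$ and apply Lemma~\ref{lem:proj} to the given
elements $f_i$. If $\Delta$ is a unit, replace it by $t_n$. After a linear change of the $t_i$,
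Weierstrass preparation makes $\Delta$ a unit times a distinguished polynomial in $t_n$ of
degree $<p$ over $\kappa\{t_1,\dots,t_{n-1}\}$. This polynomial splits in $\Lambda$. Its roots
$\alpha_i$ lie in the maximal ideal of $\OO$ and are algebraic over $\kappa(t_1,\dots,t_{n-1})$.
By induction and (M), there is a chart $\kappa\{s_1,\dots,s_{n-1}\}$ containing
$t_1,\dots,t_{n-1}$ and the $\alpha_i$, in which the nonzero $\alpha_i-\alpha_j$ are monomial.

Number the roots so that $\nu(t_n-\alpha_1)$ is maximal, and put $s_n=t_n-\alpha_1$.
The chart $\kappa\{s_1,\dots,s_n\}$ contains $\kappa\{t\}$. By (M) we may enlarge it so that
$t_n-\alpha_1$ and each $\alpha_1-\alpha_i$ are comparable under divisibility.
Then $t_n-\alpha_i$ is a unit times whichever of the two has the smaller valuation;
when the valuations are equal, this follows from the choice of $\alpha_1$.
We have found a chart $\kappa\{s\}\supset\kappa\{t\}$ in which $\Delta$ is monomial.

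Now $R$ induces a finite \'etale cover of $\Spec\kappa\{s\}[1/s_1\cdots s_n]$ of degree $<p$.
It is tame, with ramification indices dividing $e=(p-1)!$. Choose roots $s_i^{1/e}\in\OO$.
By Abhyankar's lemma (\cite{SGA1}, XIII, 5.2) its pull-back extends to a finite \'etale cover of
$\Spec\kappa\{s^{1/e}\}$. The inclusion $R\subset\OO$ gives an $\OO$-point of this cover.
It lies on a component of degree one, since $\OO$ has residue field $\kappa$.
Hence the $f_i$ are units of $\kappa\{s^{1/e}\}[1/s_1\cdots s_n]$, that is, they are monomial.
\end{proof}

A chart is a filtered union of smooth $\F_p$-algebras. Together with (M), this gives the
form of the theorem that we need.

\begin{corollary}\label{cor:smooth}
Assume $p>(n+3)\,n!$. Every finite subset of $\OO$ which generates a field of transcendence
degree $\le n$ over $\kappa$ is contained in a smooth $\F_p$-subalgebra of $\OO$.
\end{corollary}

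\section{Valuation rings and K\"ahler differentials}\label{sec:Kahler}

In this section all fields are extensions of $\Q_p$ with a real valuation $v$ extending
the $p$-adic one, so that $v(p)=1$. Let $V$ be the valuation ring of such a field $K$.
For subrings $B\subset C\subset V$, put
\[
  h(C/B):=H_1(\mathbb{L}_{C/B}\otimes^{\mathbf L}_CV),
\]
where $\mathbb L$ is the cotangent complex. If $C=B[Z_1,\dots,Z_r]/I$, this is the kernel of
$d:I\otimes V\to\bigoplus V\,dZ_i$. It commutes with filtered unions, and it does not change
when $B$ or $C$ is localized inside $V$. For $B\subset C\subset D\subset V$ there is an exact sequence
\begin{equation}\label{eq:JZ}
  h(C/B)\to h(D/B)\to h(D/C)\to\Omega_{C/B}\otimes V\to\Omega_{D/B}\otimes V .
\end{equation}
We use two theorems of Gabber and Ramero (\cite{GR03}, Thm.~6.5.8~(ii) and Thm.~6.5.20).
Let $V'\subset V$ be the valuation ring of a subfield $K'$.

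\sn
(GR1) \textit{One has $h(V/V')=0$.}

\noindent
(GR2) \textit{If $K'$ is algebraically closed, then $\Omega_{V/V'}$ is torsion-free.}

\begin{definition}
A $V$-module is \textit{$\eps$-small} if it is killed by some element of valuation $\le\eps$.
We say that $V$ is \textit{approximable} over $V'$ if, for every $\eps>0$, every finite subset
of $V$ lies in a finitely generated $V'$-subalgebra $B\subset V$ with $h(V/B)$ $\eps$-small.
\end{definition}

\begin{lemma}\label{lem:small}
Let $B\subset V$, $z_1,\dots,z_r\in V$ and $0\ne\eta\in B$ with $\eta z_i\in B$ for all $i$.
Then $\eta$ kills $\Omega_{B[z]/B}$, and $\eta^D$ kills every element of $h(B[z]/B)$ which is
a $V$-linear combination of relations of degree $\le D$.
\end{lemma}

\begin{proof}
Put $b_i=\eta z_i$. The relations $\eta Z_i-b_i$ give the first claim. If $F$ is a relation
of degree $\le D$, then $\eta^DF$ lies in the ideal they generate. Their differentials
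are linearly independent over $V$, and the second claim follows.
\end{proof}

\begin{lemma}\label{lem:approx}
$\mathrm{(i)}$ Approximability is transitive.

\sn
$\mathrm{(ii)}$ If $K/K'$ is algebraic, then $V$ is approximable over $V'$.
\end{lemma}

\begin{proof}
(i) Let $V''\subset V'\subset V$, and let $B\subset V$ be finitely generated over $V'$ with
$h(V/B)$ $\eps$-small. Being flat over the domain $V'$, the algebra $B$ is finitely
presented (\cite{RG71}, I, 3.4.7). Hence $B=B_0\otimes_AV'$, where $A\subset V'$ is finitely
generated over $V''$ and $B_0$ is flat and finitely generated over $A$. By flatness
$B_0\subset B$. After enlarging $A$, we may assume that $B_0$ contains a given finite subset
of $B$ and that $h(V'/A)$ is $\eps$-small. Then $h(B/B_0)=h(V'/A)\otimes_{V'}V$ is
$\eps$-small, and $h(V/B_0)$ is $2\eps$-small by (\ref{eq:JZ}).

\sn
(ii) By (GR1) and (\ref{eq:JZ}) we may assume that $K/K'$ is finite. Then $V$ is a
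localization of the integral closure $\wt V$ of $V'$. The trace form embeds $\wt V$ in a
finite free $V'$-module, so $\wt V$ is a successive extension of finitely many ideals of $V'$.
Each such ideal is principal up to an element of arbitrarily small valuation.
Thus there are a finite $V'$-subalgebra $B\subset\wt V$, containing any given finite set,
and $\eta\in V'$ with $v(\eta)\le\eps$ and $\eta\wt V\subset B$.
A finite $B$-algebra is presented on module generators by relations of degree $\le2$.
So $\eta^2$ kills $h(\wt V/B)=h(V/B)$ by Lemma~\ref{lem:small}. It remains to invert
finitely many units of $V$ in $B$.
\end{proof}

\begin{lemma}\label{lem:key}
Let $K'$ be pro-$p$ and $K=K'(t)$ with $t$ transcendental. Assume that
\[
  \sigma_n:=\sup\{v(g)\mid g\in K'[t]\text{ monic of degree }n\}
\]
is finite for all $n$. Then $V$ is approximable over $V'$.
\end{lemma}

\begin{proof}
The value group of $K'$ is $2$-divisible, hence dense in $\mathbb R$. Write $n=\sum n_jp^j$ with
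$0\le n_j<p$. The irreducible factors of a monic polynomial of degree $n$ have
$p$-power degree, so they can be grouped into $n_j$ polynomials of degree $p^j$ for each $j$.
Therefore $\sigma_n=\sum n_j\sigma_{p^j}$. Also $\sigma_{p^{j+1}}\ge p\sigma_{p^j}$.

\sn
\textit{Systems of polynomials}:
Let $J\ge0$ and $\delta>0$. We construct $y_0,\dots,y_J\in K'[t]$ with $\deg y_j=p^j$ and
$v(y_j)>0$, such that the products $Y_n=\prod y_j^{n_j}$ $(n<p^{J+1})$ have these properties:

\sn
(a) Every $g\in K'[t]$ with $\deg g<p^{J+1}$ and $v(g)\ge p^{J+1}\delta$ is a $V'$-linear
combination of the $Y_n$ with $n\le\deg g$.

\sn
(b) For $j<J$, one has $y_j^p=c_jy_{j+1}+\sum_{n<p^{j+1}}c_{jn}Y_n$ with $c_j,c_{jn}\in V'$
and $c_j\ne0$.

\sn
We call this a $(J,\delta)$-system. Take $\lambda>0$ very small; the implied constants in this
paragraph depend only on $J$ and $p$. Choose monic $g_j$ of degree $p^j$ with
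$v(g_j)>\sigma_{p^j}-\lambda$. Choose $a_j\in K'$ such that the numbers
$\delta_j=\sigma_{p^j}-v(a_j)$ satisfy $\delta_j=p^j\delta+O(\lambda)$ and $\delta_{j+1}\le p\delta_j$.
Put $y_j=g_j/a_j$. Then $v(Y_n)=n\delta+O(\lambda)$, and every polynomial with the same
leading term as $Y_n$ has valuation $\le n\delta+O(\lambda)$.
Subtracting leading terms one at a time, we find that the coefficients of
$g=\sum b_nY_n$ satisfy
\[
  v(b_n)\ge v(g)-n\delta-O(\lambda).
\]
This gives (a). Applied to $g=y_j^p$, it gives $c_{jn}\in V'$. Finally
$c_j=a_{j+1}/a_j^p$ has valuation
$(\sigma_{p^{j+1}}-p\sigma_{p^j})+(p\delta_j-\delta_{j+1})\ge0$. This proves (b).

For $J_0\le J$, the relations (b) with $j<J_0$ present the $V'$-algebra
$V'[y_0,\dots,y_{J_0}]$. Indeed, they reduce any monomial to a combination of monomials
whose exponents in $y_0,\dots,y_{J_0-1}$ are $<p$. The reduction terminates, since each step lowers
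either the degree in $t$ or, keeping that, the degree in the $y_j$.
The reduced monomials have distinct degrees in $t$, so they are linearly independent.

\sn
\textit{The estimate}:
Let $\Sigma\subset V$ be finite and $\eps>0$. Write the elements of $\Sigma$ as $f_i/g$, with
polynomials $f_i,g$ scaled so that $\eps<v(g)<2\eps$. Take $J$ such that all their degrees
are $<p^{J+1}$. Choose $\eta\in V'$ and $\delta>0$ with
$p^{J+1}\delta\le v(\eta)<\eps/(p(J+1))$. For a $(J,\delta)$-system $y$, the ring
$B=V'[y_0,\dots,y_J]$ contains $g$ and the $f_i$ by (a).

Let $\alpha\in h(V/B)$. It comes from some $h(B[z_1,\dots,z_r]/B)$, where it is represented by
relations of degree $\le D$, say. Write $z_i=f_i'/g'$ with polynomials such that
$0<v(g')<\eps/D$. Take a $(J',\delta')$-system $y'$, with $J'\ge J$ so large and $\delta'$ so small
that
\[
  B\subset C_0:=V'[y_0',\dots,y_J'],\qquad f_i',\,g'\in C:=V'[y'_0,\dots,y'_{J'}].
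\]
By Lemma~\ref{lem:small}, $(g')^D\alpha$ vanishes in $h(V/C)$, so it comes from $h(C/B)$.
The ring $C$ is obtained from $C_0$ by adjoining $J'-J$ variables and $J'-J$ relations~(b).
Their Jacobian matrix is triangular with nonzero diagonal, so $h(C/C_0)=0$.
Thus $(g')^D\alpha$ comes from $h(C_0/B)$.

Now $\eta y'_j\in B$ for $j\le J$, by (a). The $B$-algebra $C_0$ is presented by the
relations (b) for $y'$, together with the expressions of the $y_j$ in terms of the $Y'_n$.
All of these have degree $\le p(J+1)$. By Lemma~\ref{lem:small}, $\eta^{p(J+1)}$ kills $h(C_0/B)$.
So every $\alpha$ is killed by an element of valuation $<2\eps$, and $h(V/B)$ is $3\eps$-small.
Since $g$ kills $\Omega_{B[\Sigma]/B}$, the sequence (\ref{eq:JZ}) shows that $h(V/B[\Sigma])$ is
$5\eps$-small.
\end{proof}

\begin{proposition}\label{prop:pres}
Assume that $K$ has transcendence degree $\le d$ over $\Q_p$ and that $V$ is approximable
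over $\Z_p$. Let $V^+\subset V$ be a valuation ring of $K$ containing $\Z_p$, and
$\Sigma\subset V^+$ a finite set containing an element $y$ with $y^4=p$.
Then there are $x=(x_1,\dots,x_n)\in(V^+)^n$, whose coordinates include $\Sigma$, and polynomials
$G=(G_1,\dots,G_c)$ in $\Z_p[X_1,\dots,X_n]$ vanishing at $x$, with $n-c\le d+1$ and the
following properties. Put $E=p-Y^4$, where $Y$ is the variable corresponding to $y$.

\sn
$\mathrm{(i)}$ The matrix $J=(\partial G_i/\partial X_j)_{i,j\le c}$ is invertible at $x$, and the
entries of $J(x)^{-1}$ have valuation $>-1/8$.

\sn
$\mathrm{(ii)}$ The point $x$ is the generic point of an irreducible component of $\{G=E=0\}$.
\end{proposition}

\begin{proof}
Let $\eps=1/10$. Choose $B=\Z_p[x_1,\dots,x_n]\subset V$, with $\Sigma$ among the $x_i$, such that
$h(V/B)$ is $\eps$-small. An $x_i\notin V^+$ is a unit of $V$, and replacing it by its inverse
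does not change $h(V/B)$. So we may assume $x_i\in V^+$.
Let $d'\le d$ be the transcendence degree of $\Q_p(x)$. The module
$\Omega_{B/\Z_p}\otimes V$ has rank $d'$. It is the cokernel of the Jacobian matrix of a finite set of
generating relations of $B$. Let $T$ be its torsion submodule.

Let $\ol V$ and $\ol\Z_p$ be the valuation rings of compatible algebraic closures of $K$ and $\Q_p$.
By (GR2), the torsion of $\Omega_{\ol V/\Z_p}$ is the image of $\Omega_{\ol\Z_p/\Z_p}\otimes\ol V$.
It is a filtered union of cyclic modules, because every $O_L$ is monogenic over $\Z_p$.
So the image of $T\otimes\ol V$ in $\Omega_{\ol V/\Z_p}$ is cyclic. The kernel of this map is
$\eps$-small, by (\ref{eq:JZ}) and (GR1). Hence all but at most one of the $n-d'$ nonzero
elementary divisors of the Jacobian matrix have valuation $\le\eps$.
Put $c=n-d'-1$; it is $\ge0$ since $y$ is algebraic. Take a $c\times c$ minor of least valuation,
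and let $G$ be the corresponding relations. After renumbering the variables,
Cramer's rule gives (i).

Suppose that $dE(x)=\sum a_i\,dG_i(x)$ with $a_i\in K$. Since $v(4y^3)=3/4$, (i) gives $v(a_i)>0$.
Then $E-\sum a_iG_i$ is an element of $h(B/\Z_p)$. Its image in $h(V/\Z_p)$ vanishes by (GR1).
But its image in $H_1(\mathbb L_{\Bbbk/\Z_p})$, where $\Bbbk$ is the residue field of $V$,
is the class of $p$, which is not zero. This contradiction shows that the differentials of $G$ and $E$ are
independent at $x$. So $\{G=E=0\}$ is smooth over $\Q_p$ of dimension $d'$ at $x$,
and (ii) follows.
\end{proof}

\section{Regular covers}\label{sec:cover}

\begin{definition}
(i) A \textit{box} of dimension $d$ is a scheme
\[
  U=\Spec\Z_p[z_1,\dots,z_{e+d}]/(F_1,\dots,F_e)
\]
on which $\det(\partial F_i/\partial z_j)_{i,j\le e}$ divides some power $p^b$.
We call $z_{e+1},\dots,z_{e+d}$ its \textit{free coordinates}.

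\sn
(ii) An \textit{Eisenstein scheme} is a regular integral scheme of the form
$S=\{p=y^4\}\subset\wt S$, where $\wt S$ is affine and smooth of relative dimension one over some
$\A^r_{\Z_p}$ $(r\ge1)$, $y$ is a function on $\wt S$, and $S\to\A^r_{\Z_p}$ is quasi-finite.
\end{definition}

Consider a point of a box with values in a henselian valuation ring of mixed characteristic.
By Hensel's lemma, any change of its free coordinates by multiples of $p^{N+2b+1}$ can be completed to
a point of the box congruent to it modulo $p^N$.

\begin{theorem}\label{thm:cover}
Assume $p>(d+4)\,(d+1)!$. Let $U$ be a box of dimension $d$, and $N\ge1$.
There are finitely many morphisms $S_i\to U$ from Eisenstein schemes, and an integer $a$
prime to $p$, with the following property. For every $L$ and every $z\in U(O_L)$, there is an
extension $L'/L$ of degree $a^2$ such that $z$ is congruent modulo $p^N$ to the image of a point
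of some $S_i(O_{L'})$.
\end{theorem}

\begin{proof}
\textit{Passage to an ultraproduct}:
For each $L\subset\ol\Q_p$, choose a uniformizer $\theta$ and compatible roots $\theta^{1/a}$ for $a$
prime to $p$. Let $L_a$ be the unramified extension of degree $a$ of $L(\theta^{1/a})$, and
$\F_{L_a}$ its residue field. If $e_L$ is the ramification index of $L$, there are compatible
isomorphisms
\begin{equation}\label{eq:close}
  O_{L_a}/p\simeq\F_{L_a}[\![\theta^{1/a}]\!]/\theta^{e_L}.
\end{equation}
Say that a morphism $S\to U$ and an integer $a$ \textit{cover} the pair $(L,z)$ if $z$ is congruent
modulo $p^N$ to the image of a point of $S(O_{L_a})$. If the theorem fails, there is an ultrafilter
$\mathscr U$ on the set of pairs $(L,z)$ which contains none of the sets covered by some
$(S\to U,a)$ with $S$ Eisenstein. Form the unions of ultraproducts
\[
  \OO=\varinjlim_a\prod_{\mathscr U}O_{L_a},\qquad
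  \OO^\flat=\varinjlim_a\prod_{\mathscr U}\F_{L_a}[\![\theta^{1/a}]\!].
\]
They are henselian valuation rings. By (\ref{eq:close}) we identify $\OO/p$ with $\OO^\flat/\varpi$,
where $\varpi=(\theta^{e_L})_L$. The points $z$ define a point $z\in U(\OO)$.
To reach a contradiction, it suffices by \L o\'s's theorem to find an Eisenstein scheme
$S\to U$ and a point of $S(\OO)$ whose image is congruent to $z$ modulo $p^N$.

The fraction fields $\Lambda$ and $\Lambda^\flat$ of $\OO$ and $\OO^\flat$ are pro-$p$.
Indeed, by the structure of tame extensions, a Galois extension of $L_a$ of degree $D$ becomes a
$p$-extension over $L_{aa'}$, where $a'$ is the prime-to-$p$ part of $D^2$. The same holds for
the power series fields. The ring $\OO^\flat$ contains its residue field
$\kappa=\varinjlim\prod_{\mathscr U}\F_{L_a}$, which is infinite and perfect. So
Section~\ref{sec:chart} applies to $\OO^\flat$.

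Normalize the valuations of the factors by $v(p)=1$ and $v(\theta^{e_L})=1$. Their limits along
$\mathscr U$ are functions $v$ on $\Lambda$ and $\Lambda^\flat$ with values in $[-\infty,\infty]$.
An element with $v>0$ lies in the maximal ideal of $\OO$ or $\OO^\flat$.

\sn
\textit{Definition of a subfield}:
We construct pro-$p$ subfields $K_0\subset\dots\subset K_d$, algebraically closed in $\Lambda$,
on which $v$ is a real valuation. Let $K_0$ be the algebraic closure of $\Q_p$ in $\Lambda$.
Let $t_j$ be the $j$-th free coordinate of $z$, and put $N'=N+2b+1$.
If $t_j$ is congruent modulo $p^{N'}$ to an element of $K_{j-1}$, replace it by that element and put
$K_j=K_{j-1}$. Otherwise let $K_j$ be the algebraic closure of $K_{j-1}(t_j)$ in $\Lambda$.

In the second case, let $g$ be a monic irreducible polynomial of degree $n$ over $K_{j-1}$.
It stays irreducible over the henselian field $\Lambda$, so all its roots are at the same distance
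from $t_j$. Their mean $\beta\in K_{j-1}$ therefore satisfies
\[
  N'\ge v(t_j-\beta)\ge v(g(t_j))/n-v(n).
\]
Thus $v$ is finite on $K_{j-1}(t_j)^\times$, hence on $K_j^\times$, and the hypothesis of
Lemma~\ref{lem:key} holds. By Lemmas~\ref{lem:approx} and~\ref{lem:key}, the valuation ring $V$
of $v$ on $K=K_d$ is approximable over $\Z_p$.

We complete the new free coordinates to a point of $U(\OO)$ congruent to $z$ modulo $p^N$, and call
it $z$ again. Its coordinates are algebraic over $\Q_p(t_1,\dots,t_d)$, so they lie in
$V^+:=K\cap\OO$. Choose $\eta\in K_0$ with $\eta^8=p$, and put $y=\eta^2$.
Apply Proposition~\ref{prop:pres} to $y$ and the coordinates of $z$. We obtain $x\in\OO^n$, $G$, $E$ and $J$,
and a morphism $\Spec\Z_p[x]\to U$ sending $x$ to $z$.

\sn
\textit{A solution in characteristic $p$}:
The matrix $M_0=\eta J(x)^{-1}$ has entries in $\OO$. Lift the classes of $x$, $\eta$, $M_0$
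modulo $p$ to elements $x_0$, $\eta^\flat$, $M_0^\flat$ over $\OO^\flat$. Then
\[
  G(x_0)\equiv0,\qquad M_0^\flat J(x_0)\equiv\eta^\flat\pmod\varpi .
\]
Add $(\varpi/\eta^\flat)w$ to the first $c$ coordinates of $x_0$, where $w=(w_1,\dots,w_c)$.
Modulo the maximal ideal, the system $M_0^\flat G/\varpi=0$ then takes the form $w+\text{const}=0$.
Hensel's lemma gives $x^\flat\in(\OO^\flat)^n$ with
\[
  G(x^\flat)=0,\qquad x^\flat\equiv x_0\pmod{\varpi/\eta^\flat}.
\]
The matrix $J(x^\flat)$ is invertible and the entries of its inverse have $v\ge-1/8$.
In particular $\kappa(x^\flat)$ has transcendence degree at most $n-c\le d+1$ over $\kappa$.
The coordinate $y^\flat$ corresponding to $y$ has $v(y^\flat)=1/4$, so
$M^\flat=y^\flat J(x^\flat)^{-1}$ has entries in $\OO^\flat$.

By Corollary~\ref{cor:smooth}, the entries of $x^\flat$ and $M^\flat$ lie in a smooth
$\F_p$-subalgebra $A\subset\OO^\flat$. After localizing, $A$ lifts to a smooth $\Z_p$-algebra $\wt A$.
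As $\OO$ is henselian, the map $A\to\OO^\flat/\varpi=\OO/p$ lifts to a homomorphism $\wt A\to\OO$.
Choose lifts $\wt x$ and $\wt M$ of $x^\flat$ and $M^\flat$ over $\wt A$, and let $\wt y$ be the coordinate of
$\wt x$ corresponding to $y$. In $\wt A$ we have
\begin{equation}\label{eq:lift}
  G(\wt x)\equiv0,\qquad \wt MJ(\wt x)\equiv\wt y\pmod p .
\end{equation}
The image of $\wt x$ in $\OO^n$ is congruent to $x$ modulo $p/\eta$.

\sn
\textit{Definition of $S$}:
Introduce variables $w=(w',w'')$, with $c$ and $n-c$ components, and substitute
\[
  X=\wt x+(\wt y^{\,2}w',\ \wt y^{\,3}w'').
\]
Since $v(p/\eta)=7/8>3/4$, the map $\wt A\to\OO$ extends to a map $\wt A[w]\to\OO$ sending $X$ to $x$.
We have $Y=\wt y(1+\wt y\,l)$ with $l\in\wt A[w]$, so $p$ is divisible by $\wt y^{\,4}$ modulo $E$.
By (\ref{eq:lift}) and Taylor's formula,
\begin{equation}\label{eq:Gstar}
  \wt M\,G(X)\equiv\wt y^{\,3}G^*\pmod E,\qquad
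  G^*=w'+\wt MJ''w''+\wt y\,Q,
\end{equation}
where $J''$ consists of the remaining columns of the Jacobian matrix of $G$ at $\wt x$, and
$Q\in\wt A[w]^c$. As $G(x)=E(x)=0$, our $\OO$-point lies on $\{G^*=0\}$.
Let $\wt S$ be a small affine neighbourhood in $\{G^*=0\}$ of the image $o$ of the closed point of
$\Spec\OO$. The function $\wt y$ vanishes at $o$, and $\partial G^*/\partial w'\equiv1$ modulo $\wt y$.
So $\wt S$ is smooth over $\wt A$, hence over $\Z_p$.

Put $S=\{p=Y^4\}\subset\wt S$. It is regular at $o$, because $Y$ vanishes at $o$ and $p$ is not in
the square of the maximal ideal of $\wt S$ there. After shrinking, $S$ is regular and integral.
After adding a dummy variable and shrinking again, $\wt S$ is \'etale over some $\A^{r+1}_{\Z_p}$ with $r\ge1$.
Since $y^\flat\ne0$ in the domain $A$, the special fibre of $S$ has dimension $r$ near $o$, and so it maps
into a hypersurface of $\A^{r+1}_{\F_p}$. A triangular change of coordinates, as in Noether
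normalization, makes this hypersurface finite over $\A^r_{\F_p}$. Then $S\to\A^r_{\Z_p}$ is
quasi-finite near $o$. After a last shrinking, $S$ is an Eisenstein scheme with an $\OO$-point.

By (\ref{eq:Gstar}), $\wt MG(X)=0$ on $S$. By (\ref{eq:lift}), $\det\wt M$ is nonzero at the
$\OO$-point. As $S$ is integral, $G(X)=0$ on $S$. So $X$ defines a morphism
$S\to\{G=E=0\}$ whose image contains $x$. By Proposition~\ref{prop:pres}~(ii) it factors through
$\Spec\Z_p[x]$. The resulting morphism $S\to U$ sends the $\OO$-point to $z$, as required.
\end{proof}

\section{Zero-cycles modulo $p$}\label{sec:modp}

In this section $X$ is a smooth projective variety of dimension $d$ over $\Q_p$, not necessarily
geometrically connected. For $z\in X(L)$, we write $[z]\in\CH_0(X)$ for the direct image of
$\Spec L$. Degrees are taken over $\Q_p$.

\begin{lemma}\label{lem:pic}
Let $\cC$ be a flat projective scheme over $\Z_p$. A line bundle on $\cC$ which is trivial modulo
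$p^2$ lies in $p\Pic(\cC)$.
\end{lemma}

\begin{proof}
On the formal completion of $\cC$, the class comes from $H^1(1+p^2\OO)$, and the $p$-th power
map $1+p\OO\to1+p^2\OO$ is an isomorphism. Apply Grothendieck's existence theorem.
\end{proof}

\begin{lemma}\label{lem:cont}
Let $U$ be a box with a morphism $U_{\Q_p}\to X$. There is an $N$ such that, for every $L$,
any two points $z,z^*\in U(O_L)$ congruent modulo $p^N$ satisfy $[z]=[z^*]$ in $\CH_0(X)/p$.
\end{lemma}

\begin{proof}
Take $N=2b+3$. Write $z=(z',z'')$, where $z''$ are the free coordinates, and
$(z^*)''=z''+p^Nu$. Substitute $(z'+p^{b+1}w,\ z''+p^{2b+1}u\tau)$ in the equations $F$, and multiply by
$p^{-b-1}(\partial F/\partial z')(z)^{-1}$. We get equations in $(w,\tau)$ over $O_L$ of the form
\[
  w+(\text{a linear term in }\tau)+p(\cdots)=0 .
\]
They define a scheme mapping to $U$, whose special fibre is an affine line and which is smooth
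over $O_L$ along that line. The points $z$ and $z^*$ are sections, at $\tau=0$ and $\tau=p^2$,
which agree modulo $p^2$.
Let $\cC$ be a normal projective compactification of an integral smooth neighbourhood of the line.
Its generic fibre maps to $X$. The difference of the two sections is a Cartier divisor on $\cC$
that is trivial modulo $p^2$. Lemma~\ref{lem:pic} gives the assertion.
\end{proof}

\begin{lemma}\label{lem:gen}
Let $\pi:\cC\to\PP^1_{\Z_p}$ be finite and flat of degree $\le\delta$. Assume that the restriction of
$\pi_*\OO_{\cC}$ to $\PP^1_{\F_p}$ is a sum of line bundles of degree $\ge-h$, where $h\ge2$.
Then $\Pic(\cC)/p$ is generated by effective relative Cartier divisors of degree $O(\log h)$ over $\Z_p$.
The implied constant depends only on $\delta$ and $p$.
\end{lemma}

\begin{proof}
Let $Z$ be the special fibre, $Z_0=Z_{\mathrm{red}}$, and $\cN$ the nilradical of $\OO_Z$, so that
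$\cN^\delta=0$. We regard all sheaves as sheaves on $\PP^1$.
Let $\Gamma\subset\Pic(\cC)$ be generated by $p\Pic(\cC)$ and by the divisors in question.

\sn
\textit{The infinitesimal part}:
The bundle $\OO_{Z_0}$ has no summand of positive degree, since a function on $Z_0$ which vanishes on a
fibre of $\pi$ is zero. Write $\OO_Z=\mathscr A^+\oplus\mathscr A^-$, with summands of degree $>0$ and $\le0$
respectively. Then $\cN=\mathscr A^+\oplus\Ker(\mathscr A^-\to\OO_{Z_0})$. The kernel has degree
$\ge-\delta h$ and no summand of positive degree. Hence $\cN(\delta h)$ is globally generated.
It follows that $\cI(\delta^2h)$ is globally generated when $\cI$ is one of the sheaves
$\cN^i/\cN^{i+1}$ $(i\geq1)$ or $p\OO_\cC/p^2\OO_\cC\simeq\OO_Z$.

These sheaves are the square-zero ideals of a chain of thickenings from $Z_0$ to $\cC\otimes\Z/p^2$.
At each step, the kernel of the restriction map on Picard groups is a quotient of $H^1(\cI)$.
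Let $m$ be minimal with $p^m\ge\delta^2h$, and let $T\subset\A^1_{\F_p}$ be defined by $\tau^{p^m}=\tau$.
For $t\in T$, choose a monic lift $P_t\in\Z_p[\tau]$ of its equation.
Since $H^1(\cI(T))=0$, the group $H^1(\cI)$ is generated by the principal parts $\beta/P_t$ at the points $t\in T$,
where $\beta$ is a section of $\cI$ over $\A^1$.
Lift $\beta$ to a function $\wt\beta$ on $\pi^{-1}(\A^1_{\Z_p})$. The class of the principal part is
represented, up to sign, by the Cartier divisor on $\cC$ with local equation $(P_t+\wt\beta)/P_t$ at the points over $t$.
The function $\wt\beta$ is nilpotent modulo $p$, and $\Z_p$ is henselian. So $P_t+\wt\beta$ and $P_t$
cut out, at these points, relative Cartier divisors finite over $\Z_p$ of degree $\le\delta m$.
Together with Lemma~\ref{lem:pic}, this shows that $\Gamma$ contains the kernel of
$\Pic(\cC)\to\Pic(Z_0)$.

\sn
\textit{The reduced fibre}:
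The group $\Pic(Z_0)$ is generated by smooth closed points. Such a point, of degree $m$, lifts
to a relative Cartier divisor on $\cC$ of degree $\le\delta m$, by lifting a local equation.
It remains to show that a nonzero homomorphism $\psi:\Pic(Z_0)\to\Z/p$ is nonzero on a smooth point of
degree $O(\log h)$.

We have $\chi(\OO_{Z_0})\ge-\delta h$. So the genera of the components of the normalization of $Z_0$,
and the degree of the conductor, are $O(h)$. On some component $Z'$, with constant field $\F_q$ and
$q\le p^\delta$, the map $\psi$ is a nontrivial ray class character whose modulus is the conductor.
By Weil's theorem \cite{Wei48}, $Z'$ has $q^m+O(hq^{m/2})$ points over $\F_{q^m}$ outside the conductor.
Unless $\psi$ factors through the degree, the associated character sum over these points is
$O(hq^{m/2})$. So for a suitable $m=O(\log h)$, $\psi$ is nonzero on a point of degree dividing $m$ over $\F_q$.
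If $\psi$ factors through the degree, it is nonzero on a point of degree dividing $m$ or on one of degree
dividing $m+1$.
\end{proof}

\begin{proposition}\label{prop:log}
Let $S$ be an Eisenstein scheme with a morphism $S_{\Q_p}\to X$. There is a constant $c$ such that, for
every $L$ of degree $n$ and every $s\in S(O_L)$, the class $[s]\in\CH_0(X)/p$ is a combination of
closed points of degree $\le c\log(2n)$.
\end{proposition}

\begin{proof}
By Zariski's main theorem, $S$ is open in a scheme $\ol S$ finite over $\PP^r_{\Z_p}$.
Fix $e\ge1$ and $\delta$ such that the direct image of $\OO_{\ol S}(e)$ is generated by $\delta$ global sections.
Write $O_L=\Z_p[\theta]$. The image of $s$ in $\A^r$ is $(\gamma_1(\theta),\dots,\gamma_r(\theta))$ with
$\gamma_i\in\Z_p[\tau]$ of degree $\le n$. Adding the minimal polynomial of $\theta$, we may take $\gamma_1$
monic of degree $n$. Then $\gamma$ is a morphism $\PP^1_{\Z_p}\to\PP^r_{\Z_p}$ with $\gamma^*\OO(1)=\OO(n)$.

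The pair $(\theta,s)$ is a closed immersion of $\Spec O_L$ into $\gamma^*S$. The latter is the
hypersurface $p=y^4$ in $\gamma^*\wt S$, which is smooth of relative dimension $2$ over $\Z_p$.
So $\gamma^*S$ is regular of dimension $2$ along $\Spec O_L$.
Let $\cC_0$ be the reduced irreducible component of $\gamma^*\ol S$ through $\Spec O_L$.
It is finite and surjective over $\PP^1_{\Z_p}$. Let $\cC$ be the spectrum of the reflexive hull of its direct
image. Then $\cC$ is finite and flat over $\PP^1_{\Z_p}$, of degree $\le\delta$. The map $\cC\to\cC_0$
is an isomorphism outside finitely many closed points, and also along $\Spec O_L$, which is thus a
Cartier divisor on $\cC$.

The direct image of $\OO_\cC(en)$ is generated by global sections outside a finite set.
So Lemma~\ref{lem:gen} applies with $h=2en$. The normalization of the generic fibre of $\cC$ maps to $X$.
This gives a homomorphism $\Pic(\cC)\to\CH_0(X)$, which sends $\Spec O_L$ to $[s]$, and sends an effective
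relative Cartier divisor to an effective zero-cycle of the same degree.
\end{proof}

\begin{theorem}\label{thm:finite}
If $p>(d+4)\,(d+1)!$, then $\CH_0(X)/p$ is finite.
\end{theorem}

\begin{proof}
Cover $X$ by standard smooth affine open sets. The Berkovich space of $X$ is compact, so bounded
subsets of finitely many of them contain all the closed points of $X$. Rescaling the coordinates, we obtain
finitely many boxes $U$ of dimension $d$, with $U_{\Q_p}$ open in $X$, such that $X(L)=\bigcup U(O_L)$ for every $L$.
Choose $N$ as in Lemma~\ref{lem:cont}, and apply Theorem~\ref{thm:cover} to each box.

Let $z$ be a closed point of degree $n$. By Lemma~\ref{lem:cont}, $a^2[z]=[s]$ in $\CH_0(X)/p$, where
$s$ is an integral point of one of finitely many Eisenstein schemes, over a field of degree $a^2n$.
As $a$ is bounded and prime to $p$, Proposition~\ref{prop:log} shows that $[z]$ is a combination of points
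of degree $O(\log(2n))$. For large $n$ these degrees are $<n$. By induction, $\CH_0(X)/p$ is
generated by points of bounded degree. There are finitely many fields $L$ of bounded degree, and each
$U(O_L/p^N)$ is finite. The theorem follows from Lemma~\ref{lem:cont}.
\end{proof}

\section{Albanese kernels and Somekawa $K$-groups}\label{sec:Alb}

Now $X$ is again smooth, projective and geometrically connected of dimension $d$ over a finite
extension $k$ of $\Q_p$. By Bertini's theorem \cite{AK79}, every finite set of closed points of $X$ lies on a
smooth geometrically connected curve in $X$. The next result needs no bound on $p$.

\begin{proposition}\label{prop:rank}
Every homomorphism $\chi:A_0(X)\to\Z_p$ vanishes on $T(X)$.
\end{proposition}

\begin{proof}
We may assume $d\ge2$. Composing $\chi$ with a norm map, we may also assume that there is a point $x\in X(k)$.
Let $C$ be a smooth projective connected curve with a rational point and a morphism to $X$.
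The group $J_C(k)$ has a subgroup of finite index isomorphic to a power of $\Z_p$, so $\chi$ is
automatically continuous on it. Hence there is a unique $\omega_C\in H^0(C,\Omega^1_{C/k})$ with
\[
  \chi|_{J_C(k)}=\Tr_{k/\Q_p}\textstyle\int\omega_C ,
\]
where the integral is defined by the logarithm of $J_C$. We show that the $\omega_C$ come from a single form on $X$.

\sn
\textit{Analyticity}:
Let $u_1,\dots,u_d$ be general hyperplane sections through $x$, let $u_0$ be one not through $x$, and put
$t_i=u_i/u_0$. These are local coordinates at $x$. For small $t\in k^d$ let $x(t)\in X(k)$ be the
corresponding point, and put $f(t)=\chi([x(t)]-[x])$.

Fix $i$. For $b=(b_j)_{j\ne i}$ near $0$, the curves $\{u_j=b_ju_0,\ j\neq i\}$ form a smooth projective family.
Let $\eta_1,\dots,\eta_g$ be a basis of its relative differentials. On a small polydisc,
\[
  f(t)=f(t|_{t_i=0})+\Tr_{k/\Q_p}\sum_lc_l(b)\int_0^{t_i}\eta_l\qquad(b_j=t_j),
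\]
with $c_l(b)\in k$. At $b=0$, the $c_l$ are determined $\Q_p$-linearly by the values of the last term at
finitely many $t_i$. By continuity of the integrals, the same holds with a uniform bound for $b$ near $0$.
As $f$ is bounded, so are the $c_l(b)$.

Rescale the coordinates by a large power of $p$, and choose a $\Z_p$-basis of $O_k$. Then $f$ becomes a
function on $\Z_p^r$, where $r=d[k:\Q_p]$. In each variable separately it is a power series whose $m$-th
coefficient is $O(|p|^{2rm})$, uniformly in the other variables. So $f$ is continuous, and its Mahler
coefficient of index $(m_1,\dots,m_r)$ is $O(|p|^{2r\max m_i})$, hence $O(|p|^{2\sum m_i})$.
Therefore its Mahler expansion is a convergent power series.

Rewrite this series in the variables $\sigma(t_i)$, where $\sigma$ runs over the $\Q_p$-embeddings $k\to\ol k$.
Let $F\in\ol k[\![t]\!]$ be the part involving only the inclusion $\sigma=\mathrm{id}$.
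Suppose that $C$ has a rational point mapping to $x$. Restricting $f$ to $C$ and comparing the parts that involve only
$\sigma=\mathrm{id}$, we find that
\begin{equation}\label{eq:dF}
  dF\ \text{ pulls back to the expansion of }\omega_C .
\end{equation}
Applying this to the curves lying over the lines through $t=0$ gives $F\in k[\![t]\!]$.

\sn
\textit{Algebraicity}:
Fix $a_1,\dots,a_{d-1}\in\{1,2\}$ and $a_d=1$, and put $b_i=t_i/t_d^{a_i}$ for $i<d$.
Then $k(X)$ is the function field of a smooth projective curve over $k(b)$. This curve has a rational point mapping to $x$,
with completed local ring $k(b)[\![t_d]\!]\supset k[\![t]\!]$. Spread it out over an open subset of $\A^{d-1}$.
By (\ref{eq:dF}), for a Zariski dense set of $b\in k^{d-1}$, the differential of
$F(b_1t_d^{a_1},\dots,b_{d-1}t_d^{a_{d-1}},t_d)$ is a linear combination of the expansions of a basis of the
regular differentials on the fibre. This is a rank condition on a matrix with entries in $k(b)$,
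so it holds over $k(b)$. Hence
\[
  \sum_ia_it_i\,\partial F/\partial t_i\in k(X).
\]
Varying the $a_i$, we see that $\omega=dF$ is a rational $1$-form on $X$. By (\ref{eq:dF}) it is regular on
every smooth curve through $x$. A general complete intersection curve of high degree through $x$ meets a given
divisor at a general point and in a general direction. So $\omega$ has no pole, and it comes from an invariant form on $\Alb_X$.

The homomorphism $\Tr_{k/\Q_p}\int\omega:A_0(X)\to\Q_p$ factors through $\Alb_X(k)$. It agrees with $\chi$ on
$J_C(k)$ for every smooth curve $C\subset X$ through $x$. These groups generate $A_0(X)$, and the assertion follows.
\end{proof}

\begin{theorem}\label{thm:main}
Assume $p>(d+4)\,(d+1)!$. Then $T(X)$ is the direct sum of a finite group and a divisible group $D$, and
$A_0(X)$ is the direct sum of $D$, a finite group and $\Z_p^{\,r}$, where $r=[k:\Q_p]\dim\Alb_X$.
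\end{theorem}

\begin{proof}
Put $A=A_0(X)$ and $T=T(X)$. For a smooth complete intersection curve $C\subset X$, the map
$J_C\to\Alb_X$ is surjective, and $\Pic^0(C)$ has finite index in $J_C(k)$. So the image $I$ of $A$ in $\Alb_X(k)$
is open, and $I$ is the sum of $\Z_p^{\,r}$ and a finite group.

By (\ref{eq:SS}) and Theorem~\ref{thm:finite}, the completion $\widehat A=\varprojlim A/n$ is a finite product of
finitely generated $\Z_\ell$-modules $\widehat A_\ell$. For $\ell\ne p$ we have $\Hom(A,\Z_\ell)=0$, since this holds on
curves. So $\widehat A_\ell$ is finite. By Proposition~\ref{prop:rank}, $\Hom(A,\Z_p)=\Hom(I,\Z_p)$, so
$\widehat A_p$ has rank $r$. Thus the surjection $\widehat A\to I$ has finite kernel. In the exact sequence
\[
  I[n]\to T/n\to A/n\to I/n\to0,
\]
both $I[n]$ and the kernel of $A/n\to I/n$ therefore have order bounded independently of $n$. So does $T/n$.
If $T/n_0$ has maximal order, then $D=n_0T$ is divisible and of finite index in $T$.
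It is a direct summand of $T$ and of $A$. Passing to the limit over $n$ gives an exact sequence
$0\to T/D\to\widehat A\to I\to0$. Hence $A/D\simeq\widehat A$, which has the asserted form.
\end{proof}

\begin{corollary}\label{cor:Som}
Assume $p>(d+4)\,(d+1)!$.

\sn
$\mathrm{(i)}$ Let $A_1,\dots,A_r$ $(r\ge2)$ be abelian varieties over $k$. Suppose that $\sum\dim A_i\le d$,
or that $r\le d$ and the $A_i$ are Jacobians of curves with rational points.
Then $K(k;A_1,\dots,A_r)$ is the direct sum of a finite group and a divisible group.

\sn
$\mathrm{(ii)}$ If $X$ is rationally connected of dimension $d$, then $A_0(X)$ is finite.
\end{corollary}

\begin{proof}
(i) A quotient of a group with a divisible subgroup of finite index has the same property.
So it suffices to write $K(k;A_1,\dots,A_r)$ as a quotient of the Albanese kernel of a variety of dimension $\le d$.
For Jacobians of pointed curves $C_i$, it is a direct summand of $T(C_1\times\dots\times C_r)$
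(\cite{RS00}, Cor.~2.4.1 and Rem.~2.4.2). In general, put $X=A_1\times\dots\times A_r$.
By the Weil reciprocity relation, the rule $[x]\mapsto\{x_1,\dots,x_r\}_{k(x)/k}$ defines a homomorphism
$\CH_0(X)\to K(k;A_1,\dots,A_r)$. The symbol $\{x_1,\dots,x_r\}_{L/k}$ is the image of the norm of
$([x_1]-[0])\times\dots\times([x_r]-[0])$, which lies in $T(X)$ because $r\ge2$.

\sn
(ii) Here $\Alb_X=0$, and $A_0(X)$ has finite exponent by the decomposition of the diagonal \cite{BS83}.
So its divisible part vanishes.
\end{proof}

\end{document}
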